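# Five Feistel rounds give optimal security against chosen-plaintext and chosen-ciphertext attacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the five-round Feistel network on $2n$ bits, with independent random round functions, is indistinguishable from a random permutation for adversaries making $q\le 2^{(1-\varepsilon)n}$ adaptive queries to the permutation and its inverse. The distinguishing advantage is $O_\varepsilon(q/2^n)$. Neither the exponent nor the number of rounds can be improved. Security at this level against inverse queries had been obtained by Patarin with six rounds. The proof bounds the probability of a transcript from below by an average, over a random set partition, of a ratio of two counts of samples without replacement, and shows that the two counts nearly agree.

## 1 Introduction

The Feistel network is the standard way to turn random functions into a random permutation. A basic question about it is how many rounds are needed before an adversary with unlimited computing power must make almost as many queries as the round functions have entries. We answer this question for adversaries who may both encrypt and decrypt.

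The main new ingredient is a sampler for the hidden values of the network. It draws the collisions in the middle round first, and then corrects the outer round functions to fit them. Below we recall the earlier results and explain what is special about five rounds.

**Luby–Rackoff and the birthday bound.** Let $G=\mathbb F_2^n$ and $N=2^n$. Given independent uniformly random functions $f_1,\dots,f_r:G\to G$, the network $\Psi_r$ maps $(x_0,x_1)$ to $(x_r,x_{r+1})$, where
$$x_{j+1}=x_{j-1}+f_j(x_j).$$
Let $\mathrm{Adv}_r(q)$ be the largest advantage in distinguishing $\Psi_r$ from a uniform permutation of $G^2$ with $q$ adaptive queries in either direction.

Luby and Rackoff [7] showed that $\mathrm{Adv}_4(q)$ is small for $q\ll N^{1/2}$. This is sharp, since $O(N^{1/2})$ chosen plaintexts break four rounds [1, 10]. No fixed number of rounds withstands more than $O(N)$ queries.

**More rounds; inverse queries.** Maurer and Pietrzak [8] and Hoang and Rogaway [5] reach $q=N^{1-\varepsilon}$ with a number of rounds that grows as $\varepsilon\to0$. Patarin reached it with ten rounds [11]. He then obtained security for $q\ll N$ with five rounds against chosen plaintexts, and with six rounds when inverse queries are allowed [12]; see also [9]. His approach sums over collision patterns and counts pairwise distinct solutions of linear equations, a subject now called mirror theory. Cogliati, Dutta, Nandi, Patarin and Saha [3] gave a complete proof of the counting theorem in a wide range and revisited the six-round analysis. These results do not cover five rounds with inverse queries, and we know of no complete proof for that case.

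Two difficulties arise. First, the adversary can reuse half of an answer in later queries, so no outer round function is reserved for masking answers. Second, collisions can force other collisions. Suppose two pairs of queries each collide in $x_2$ and have the same difference in $x_1$. Then one collision in $x_3$ between the pairs forces a second. For structured queries and $q$ close to $N$ this happens many times, so it cannot be discarded as a rare event.

**Main results.** Five rounds nevertheless suffice.

**Theorem 1.1.** *For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that, for all $n$ and all $q\le N^{1-\varepsilon}$,*
$$\mathrm{Adv}_5(q)\le C_\varepsilon\,\frac qN .$$

The same bound follows for every $r\ge5$, because an adversary can simulate additional independent rounds. Thus the security exponent is $1/2$ for four rounds and $1$ from five rounds on. We do not track $C_\varepsilon$, and we make no claim for $q$ proportional to $N$.

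**Sampling the hidden values.** We choose trial values for $f_1$ and $f_5$ and use them to generate the partition of the queries by their value of $x_3$. This partition already contains the forced collisions. We then correct the trial values so that $f_3$ can be a function, always keeping the value used by the most queries. The corrections alter the equations satisfied by the $x_3$'s, and the work lies in showing that the number of solutions hardly changes.

We use Patarin's coefficients H technique [13] and his summation over collision patterns. The involution in Section 3 is a Kempe chain exchange, as in the cluster algorithm of Dress and Krauth [4]. The forest in Section 4 plays the same role as in cuckoo hashing [6]. Everything needed for Theorem 1.1 is proved below.

Section 2 fixes notation, and Section 3 compares numbers of solutions. Section 4 constructs the sampler, and Section 5 develops a method for counting its local configurations. Section 6 applies the method and completes the proof. Section 7 discusses optimality.

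## 2 Preliminaries and notations

Fix $\varepsilon$ and put
$$\lambda=q/N,\qquad L=\lceil1/\varepsilon\rceil,\qquad s=10L+10 .$$
Then $q\lambda^L\le\lambda$. The word "bounded" and the notation $O(\cdot)$ refer to constants depending only on $\varepsilon$. We may assume that $N$ is large, and that the adversary is deterministic and makes exactly $q$ queries, none with an answer it already knows.

### 2.1 Transcripts

We record a transcript $\tau$ as a directed multigraph with one *edge* $i\in\{1,\dots,q\}$ per query. An edge has two *ends*:

- the plaintext end has *side* $0$, *label* $x_1$ and *mask* $x_0$;
- the ciphertext end has side $1$, label $x_5$ and mask $x_6$.

The *vertex* of an end is its pair (side, label). Let $V$ be the set of vertices that occur, and write $r(v)$ for the label of $v$.

The end submitted by the adversary is the *tail end*, with vertex $u_i$ and mask $m_i$. The answer is the *head end*, with vertex $v_i$ and mask $m_i'$. We call $u_i$ the tail and $v_i$ the head of $i$, and put $c_i=m_i+m_i'$. We write $\deg v$ for the out-degree, so $\sum_v\deg v=q$. Distinct ends at the same vertex have distinct masks.

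**Lemma 2.1.** *There is $K=K(\varepsilon)$ such that, with probability $1-O(\lambda)$, the transcript of a uniform permutation has the following properties.*

- **(R1)** *The maps $i\mapsto r(v_i)$ and $i\mapsto r(u_i)+r(v_i)$ are at most $K$-to-one.*
- **(R2)** *For each $d$, at most $K$ pairs $i\ne j$ satisfy $v_i=v_j$ and $m_i'+m_j'+m_j=d$.*
- **(R3)** *For each $\gamma,\delta,d$, at most $K$ pairs $i\neq j$ satisfy*
$$r(u_i)+r(u_j)=\gamma,\qquad m_i+m_j=\delta,\qquad r(v_i)+r(v_j)=d.$$
- **(R4)** *There is no directed cycle of length at most $s$.*

*Proof.* Given the past, each answer is uniform on at least $N^2/2$ values. Fix the parameters in one of (R1)–(R3). A query creates a new instance with conditional probability $O(1/N)$. For (R1) this is clear. For (R2), each earlier edge prescribes at most two answers. For (R3), $\gamma$ and $\delta$ leave at most two earlier edges, and each prescribes the label of the answer.

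The probability that $k$ queries create instances is therefore $O(\lambda^k)$. Take $k=5L$ and sum over the at most $N^3$ parameter values. This proves (R1). It also proves (R2) and (R3), since under (R1) one query creates boundedly many instances.

Finally, under (R1) the tail of a query has boundedly many ancestors within distance $s$. Its head is one of them with probability $O(1/N)$. ∎

Such transcripts are called *regular*. From now on we fix a regular $\tau$. Let $P(\tau)$ be the probability that $\Psi_5$ agrees with its $q$ plaintext–ciphertext pairs.

### 2.2 Systems of equations

Given $a:V\to G$, an end with vertex $v$ and mask $m$ has *position* $m+a(v)$. Its *cell* is the pair (side, position). Write $p_i$ and $p_i'$ for the positions of the tail end and head end of $i$.

Regard $(f_1,f_5)$ as a function $a$ on vertices and $(f_2,f_4)$ as a function $g$ on cells. The two positions of a query are then its values $x_2$ and $x_4$. Query $i$ is answered correctly if and only if there is a value $y_i$, namely $x_3$, with
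$$y_i=r(u_i)+g(\text{tail cell of }i)=r(v_i)+g(\text{head cell of }i),\qquad f_3(y_i)=p_i+p_i'. \tag{2.1}$$

Let $\pi$ be a partition of the edges into *blocks*. A set of ends, each with a cell, defines a *system* $\Gamma$. This is a bipartite multigraph on blocks and cells with one *arc* per end. The arc joins the block of that edge to the cell of that end, and it carries the label of the end.

A *solution* of $\Gamma$ assigns elements of $G$ to blocks and cells so that distinct blocks get distinct values, and the values at the two extremities of each arc add up to its label. Put
$$Z(\Gamma)=N^{\#\text{arcs}-\#\text{cells}}\cdot\#\{\text{solutions}\}.$$
Adding an isolated cell does not change $Z$.

Let $\Gamma(a,\pi)$ be the system of all $2q$ ends. Summing (2.1) over $a$ and over the partition by the values $y_i$ gives
$$N^{2q}P(\tau)=\sum_{a,\pi}N^{-|V|-|\pi|}\,Z(\Gamma(a,\pi))\;\mathbf 1\{p_i+p_i'\text{ is constant on each block}\}. \tag{2.2}$$

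## 3 Sampling without replacement under linear constraints

Let $\Gamma_0\subseteq\Gamma$ be systems on the same blocks. Suppose that $\Gamma_0$ has a solution and that every cycle of $\Gamma$ lies in $\Gamma_0$. Two blocks in one component of $\Gamma$ then have a well-defined *offset*, the sum of the labels along any path between them.

Let $\mathcal N_\ell(\Gamma)$ count the sequences of $\ell+1$ ordered pairs of distinct blocks such that:

- each pair lies in one component of $\Gamma$;
- the first pair does not lie in one component of $\Gamma_0$;
- the $\ell+1$ offsets add up to zero.

**Lemma 3.1.** *Suppose that $\Gamma$ has at most $q$ blocks and $2q$ arcs, that each component has at most $\xi$ blocks, and that $4\xi q\le N$. Put*
$$\eta(\Gamma)=8\xi^2\lambda+2\sum_{\ell\ge0}(2/N)^\ell\,\mathcal N_\ell(\Gamma).$$
*If $\eta=\eta(\Gamma)<1$, then $(1-\eta)Z(\Gamma_0)\le Z(\Gamma)\le e^\eta Z(\Gamma_0)$.*

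*Proof.* Add the missing arcs one at a time. The next arc joins two different components $A,A'$. Take a uniform solution of the current system, and let $D$ be the sum of the label of the arc and the values at its extremities. Adding the arc multiplies $Z$ by $N\Pr(D=0)$.

A solution is specified by one translation in $G$ for each component. Given the others, each translation is uniform on at least $N-\xi q\ge N/2$ values.

For $\delta\ne0$, call two components adjacent if they contain blocks whose values differ by $\delta$. Add $\delta$ to all values in the components connected to $A$ by this relation. This preserves the solutions and the adjacency relation, so it is an involution. Let $E_\delta$ be the event that $A'$ is connected to $A$. Outside $E_\delta$, the involution replaces $D$ by $D+\delta$. Hence
$$N\Pr(D=0)-1=\sum_{\delta\ne0}\bigl[\Pr(D=0,E_\delta)-\Pr(D=\delta,E_\delta)\bigr]. \tag{3.1}$$

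On $E_\delta$ there is a chain of distinct components $A=A_0,\dots,A_{\ell+1}=A'$, each consecutive two containing blocks whose values differ by $\delta$. In each intermediate component the entering and leaving blocks are distinct, by injectivity. There are at most $\xi^2(\xi q)^\ell$ choices of these blocks.

Fix such a choice. For given $\delta$, its $\ell+1$ equations hold with probability at most $(2/N)^{\ell+1}$. Let $\Omega$ be the sum of the offsets of the $\ell$ intermediate pairs and of the pair formed by the first and last blocks. Adding the equations shows that $D=\iota\delta$, where $\iota\in\{0,1\}$, implies
$$(\ell+1+\iota)\,\delta=\Omega .$$
If the coefficient is odd, only one $\delta$ contributes. If it is even, there is a contribution only when $\Omega=0$, and its sum over $\delta$ is at most $2(2/N)^\ell$.

The absolute value of (3.1) is therefore at most $4\xi^2/N$, plus $2(2/N)^\ell$ for each choice with $\Omega=0$. Any pair of blocks becomes connected at only one step, so these errors total at most $\eta$. Multiplying the factors proves the lemma. ∎

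## 4 A representation of the transcript probability

### 4.1 The sampler

Choose $\alpha:V\to G$ and a function $g$ on cells, uniformly and independently. The *trial cell* of an edge is the cell of its tail end under $\alpha$. Put
$$y_i=r(u_i)+g(\text{trial cell of }i),$$
and let $\pi$ be the partition by these values. Two distinct edges in the same block form a *link*, and each of them is called *linked*. Edges with the same trial cell never form a link, since they would have the same tail end.

Let $H$ be the bipartite multigraph on $V$ and the blocks in which edge $i$ joins $v_i$ to the block of $i$. The vertices of $V$ in one component of $H$ form a *cluster*. We write $\mathrm{Cl}(v)$ for the cluster of $v$, and $\mathrm{Cl}(B)$ for the cluster containing the heads of a block $B$.

One cluster *precedes* another if some linked edge has its tail in the first and its head in the second. Call $\pi$ *solvable* if $H$ is a forest and precedence has no cycles, including cycles of length one.

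In each cluster choose as *root* a vertex of largest out-degree, breaking ties by a fixed order. The other vertices are *derived*. If $\pi$ is solvable, there is a unique $a:V\to G$ that equals $\alpha$ at the roots and makes $p_i+p_i'=c_i+a(u_i)+a(v_i)$ constant on blocks. It is given recursively by
$$a(v)=\alpha(z)+\sum_i\bigl(c_i+a(u_i)\bigr), \tag{4.1}$$
where $z$ is the root of $\mathrm{Cl}(v)$ and $i$ runs over the path from $v$ to $z$ in $H$. Positions and cells under this $a$ are called *true*.

We obtain three systems:

- the *trial system* $\Gamma_{\rm trial}$, formed by all tail ends with their trial cells;
- the *true system* $\Gamma_{\rm true}=\Gamma(a,\pi)$;
- the *base system* $\Gamma_0$, formed by the tail ends at roots.

The base system is contained in both of the others. Arcs outside it are called *marked*. They come from head ends and from ends at derived vertices.

**Proposition 4.1.** *We have*
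$$N^{2q}P(\tau)\ \ge\ \mathbb E\left[\mathbf 1\{\pi\text{ solvable}\}\,\frac{Z(\Gamma_{\rm true})}{Z(\Gamma_{\rm trial})}\right].$$

*Proof.* If $\pi$ is solvable, the forest $H$ has $|V|+|\pi|-q$ components, so there are $q-|\pi|$ derived vertices. Each $a$ admitted in (2.2) then comes from exactly $N^{q-|\pi|}$ functions $\alpha$. Thus (2.2) is at least
$$\sum_{\alpha}\ \sum_{\pi\text{ solvable}}N^{-|V|-q}\,Z(\Gamma_{\rm true}).$$
The sampler produces $(\alpha,\pi)$ with probability $N^{-|V|-q}Z(\Gamma_{\rm trial})$. ∎

All probabilities below refer to the sampler. Let $U(v)$ be the union of $\mathrm{Cl}(v)$ and all clusters that precede it directly or indirectly. For an edge $t$ put $U(t)=U(u_t)\cup U(v_t)$. For a block, or a path in a system, take the union of $U(t)$ over the edges in its blocks. The *edges of* such a set $U$ are the linked edges with head in $U$.

### 4.2 Local structure

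A *family* is built from one edge $t_0$ by steps of two kinds:

1. Add an edge whose head is an endpoint of an edge already present.
2. Choose a link $\{i,j\}$, where $i$ is present and $j$ is not yet connected to $i$ by chosen links, and add $j$.

The *tips* are $v_{t_0}$ and the heads $v_j$ from the steps of the second kind. A *sink* is a head that is not the tail of any edge of the family. Every sink is a tip.

**Lemma 4.2.** *With probability $1-O(\lambda)$, every family built in fewer than $s$ steps has fewer than $L$ chosen links and satisfies:*

- **(a)** *its edges have distinct trial cells;*
- **(b)** *its tips are distinct, and none is the tail of one of its edges.*

*Proof.* By (R4), a family has no directed cycle. Given its shape, all its edges are found by moving backwards from its sinks, with at most $K$ choices per move. So there are $O(q^k)$ possible families with $k$ sinks.

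Consider the first step at which (a) or (b) fails, and let $h$ be the number of chosen links. Given $\alpha$, these links hold with probability at most $N^{-h}$. Indeed, they form a forest on the trial cells unless the last step chooses $\{i,j\}$, where $j$ shares its trial cell with an edge $j'\ne j$ already known to be in the block of $i$. In that case $j$ and $j'$ would form a link, which is impossible.

If (b) fails, there are at most $h$ sinks, and $h\ge1$. The expected number of such families is $O(\lambda^h)$.

If (a) fails, two edges with different tails have the same trial cell. This has probability $1/N$, so the expected number is $O(q^{h+1}N^{-h-1})$.

Finally, the expected number of families with $L$ links and no failure is $O(q\lambda^L)$. ∎

By (b), each chosen link brings in a vertex that was not present before. The chosen links therefore form a forest on the heads. If they span a cluster, then
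$$\text{that cluster contains at most one tail of the family, and none if it contains }v_{t_0}. \tag{4.2}$$
An edge $t$ and the edges of $U(t)$ can be built into a family with at most two steps per link. If $v_t\in U(t')$, the same holds for $t$, $t'$ and the edges of $U(t)\cup U(t')$, with one extra step. This gives the following.

**Corollary 4.3.** *On the event of Lemma 4.2:*

1. *$\pi$ is solvable, all blocks and all sets $U(t)$ have bounded size, and $\mathrm{Cl}(v_t)\cap U(u_t)=\emptyset$ for every $t$.*
2. *If $v_t\in U(t')$, then $t$, $t'$ and the edges of $U(t)\cup U(t')$ have distinct trial cells whenever they are distinct edges.*

The corresponding statement for true cells needs one more argument.

**Lemma 4.4.** *Outside a further event of probability $O(\lambda)$, if $v_t\in U(t')$, then no end of $t$ has the same true cell as a different end of $t'$.*

*Proof.* Let $F$ be the family formed by $t$, $t'$ and the edges of $U(t)\cup U(t')$, with $h$ chosen links. Two ends in the same cell have different vertices $w,w'$. By (4.1), equality of their positions is an affine equation in $\alpha$ determined by $F$. If this equation is not constant in $\alpha$, the expected number of occurrences is $O(q^{h+1}N^{-h-1})$.

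Suppose it is constant. A nonempty sum of values of $a$ at vertices in distinct clusters is never constant: one of those clusters precedes none of the others, even indirectly, and its root occurs exactly once. So $w$ and $w'$ lie in one cluster, and
$$a(w)+a(w')=\sum_{i\in Q}\bigl(c_i+a(u_i)\bigr),$$
where $Q$ is the path between them in $H$. By (4.2), distinct tails of $F$ lie in distinct clusters. Each tail therefore occurs an even number of times on $Q$. The equation becomes
$$m+\tilde m=\sum_{i\in Q}c_i, \tag{4.3}$$
where $m$ and $\tilde m$ are the masks of the two ends.

By (4.2), one of the two vertices, say $w$, is a sink. Its end is the head end of an edge $k$, so $m=m_k'$. Let $j$ be the edge of $Q$ at $w$.

There is no directed path in $F$ from $\mathrm{Cl}(w)$ to $w$. Otherwise (4.2) would fail for a family started at the last edge of that path. Consequently, the edges of $Q$ other than $j$, and the edge carrying the second end, are determined up to $O(1)$ choices by the sinks other than $w$.

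Now (4.3) prescribes $m_k'+m_j'+m_j$. If $j\ne k$, then (R2) leaves $O(1)$ choices for $w$. If $j=k$, it prescribes $m_j$. Since $u_j$ is also the tail of another edge of $Q$, this determines $j$.

There are thus $O(q^h)$ possible families, with $h\ge1$, and the expected number that occur is $O(\lambda)$. ∎

Let $\mathcal T$ be the event on which Lemmas 4.2 and 4.4 hold.

## 5 Counting local configurations

### 5.1 Searches

We organize first moment estimates as *searches*. A search has boundedly many steps, each of one of three kinds:

- choose an edge or vertex, branching over all permitted choices;
- *read* $\alpha$ at a vertex;
- *assert* a link or an equation, stopping the branch if it is false.

Before asserting a link $\{i,j\}$, we always read $\alpha(u_i)$ and $\alpha(u_j)$. The *cost* of a search is its expected number of completed branches.

To bound the expected number of configurations of some kind, we give a search with a completed branch for each of them. This is only required on $\mathcal T$ and on any other events already shown to hold. We may therefore discard branches that contradict those events. We may also split into boundedly many cases.

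Given the history of a branch, the unread values of $\alpha$ are independent and uniform, and $g$ is uniform subject to the asserted links. It suffices to bound the conditional cost of each step and multiply. Two assertions cost at most $1/N$:

- an equation in which an unread value of $\alpha$ has coefficient one;
- an *independent* link, meaning that its two trial cells are not joined by a chain of previously asserted links.

To *open* $v$ is to guess $U(v)$, assert links spanning the blocks of its edges, and read $U(v)\setminus\mathrm{Cl}(v)$. Then (4.1) expresses $a(v)$ as $\alpha(z)$ plus a known term, where $z$ is the root. Opening $v$ does not read $z$. To *evaluate* $v$ is to open it and read $z$. When $v$ is a root, we can simply use $a(v)=\alpha(v)$ and assert no link.

The *leading vertex* of an end is its vertex in the trial system, and the root of that vertex in the true system.

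**Lemma 5.1.** *Each of the following moves costs $O(1)$:*

1. *from a known vertex to an edge with that head;*
2. *from a known edge to an edge linked to it;*
3. *from a known cell to an end in that cell, in either system.*

*In particular, evaluating $v$, or moving from $v$ to a vertex of $U(v)$, costs $O(1)$. If the leading vertex of the end in move 3 is unread, that move costs $O(\lambda)$.*

*Proof.* Move 1 follows from (R1).

Consider move 3 for a trial cell. A vertex already read has at most one end in the cell. For unread vertices, choose the end in at most $q$ ways and assert its position, at total cost $O(\lambda)$.

For move 2, if the trial cell of the new edge occurs in an asserted link, use the preceding case. Otherwise the link is independent, and the cost is at most $q/N$. Moves 1 and 2 suffice to explore $U(v)$.

Finally, consider a true cell. If the leading vertex has been read, move from it to the vertex of the end and evaluate that vertex. The mask is then determined. Otherwise choose the end, open its vertex and assert its position, at cost $O(\lambda)$. ∎

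It follows that finding a path $P$ of bounded length in either system costs $O(q)$, or $O(1)$ if one of its edges is known. This search reads only vertices of $U(P)$ and asserts only links between edges of $U(P)$.

Call a cluster *touched* if a linked edge with head in it has a trial cell occurring in an asserted link. A vertex in a touched cluster can be reached at cost $O(1)$.

**Lemma 5.2.** *For untouched clusters:*

1. *Joining two known distinct vertices of the cluster by links costs $O(1/N)$.*
2. *For a known tail $u$, certifying that $u$ is derived costs $O(\lambda/\deg u)$.*

*Proof.* A chain of $h$ links has $O(q^{h-1})$ choices. Its links are independent by Corollary 4.3(2). For the second statement, join $u$ to its root. The root has out-degree at least $\deg u$, so it has at most $q/\deg u$ choices. ∎

### 5.2 Three completion estimates

The first estimate concerns a block joining two cells.

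**Lemma 5.3.** *Let two cells be known. Finding a block $B$ with two distinct arcs to these cells costs $O(1/N)$, provided no vertex of $\mathrm{Cl}(B)$ has been read. If both arcs are tail arcs, we require in addition that the link between their edges be independent once the two tail ends have been found.*

*Proof.* For two tail arcs, find both ends by move 3 and assert the link.

For a tail arc and a head arc, find the first by move 3. The second belongs to the same edge or is reached by move 2. Open its head and assert its position. The root of $\mathrm{Cl}(B)$ is still unread, so this costs $O(1/N)$.

Suppose both are head arcs, of edges $t\ne t'$. Then $p_t+p_{t'}=p_t'+p_{t'}'$ is known. If the trial cell of $t$ occurs in an asserted link, find $t$ by move 3 and $t'$ by move 2, and finish as before.

Otherwise choose $t$ in $q$ ways, evaluate its tail, and find the tail end of $t'$ by move 3. By Corollary 4.3, the trial cell of $t$ still occurs in no asserted link. Assert the independent link $\{t,t'\}$, open $v_t$, and assert $p_t'$. The cost is $O(q/N^2)$. ∎

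The next two estimates will let us exploit a prescribed sum of labels.

**Lemma 5.4.** *Let $\delta\in G$, and let $\mathcal P$ be a set of $O(q)$ pairs of distinct edges such that:*

- **(i)** *only $O(1)$ pairs have any given tails and any given value of $m_t+m_{t'}$;*
- **(ii)** *only $O(1)$ pairs have $u_t=u_{t'}$ and $m_t+m_{t'}=\delta$.*

*Then finding $(t,t')\in\mathcal P$ with true positions satisfying $p_t+p_{t'}=\delta$ costs $O(1)$.*

*Proof.* Write $u,u'$ for the tails and $z,z'$ for their roots. If $u=u'$, use (ii). If both tails can be reached at cost $O(1)$, evaluate them and use (i).

Suppose $u\ne u'$ and $z=z'$. If the cluster is touched, both tails can be reached. Otherwise choose the pair and join $u$ to $u'$ by Lemma 5.2, at cost $O(\lambda)$.

Suppose $z\ne z'$. If one root is unread and lies outside $U$ of the other tail, choose the pair, open both tails, and assert the equation. This costs $O(\lambda)$. Otherwise, since precedence is acyclic, we may assume that $z\notin U(u')$, so $z$ has been read. Then $u$ can be reached. So can $u'$, because $z'$ has been read or belongs to $U(u)$. ∎

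**Lemma 5.5.** *Let $d\in G$. In either system, consider distinct edges $t,t'$ whose tail ends share a cell, with $u_t$ derived and $r(u_t)+r(u_{t'})=d$. Finding such a pair costs $O(1)$ if no link has been asserted. In general it costs $O(\Delta)$ if we require $\deg u_t\le\Delta$, where $\Delta\ge1$.*

*Proof.* The tail $u=u_t$ determines $u'=u_{t'}$, and $u\ne u'$. Once their values are known, at most $\deg u$ pairs remain. If $\mathrm{Cl}(u)$ is touched, reach $u$ at cost $O(1)$. This gives $O(\Delta)$.

Assume that $\mathrm{Cl}(u)$ is untouched. Three procedures are available.

**(A)** If $u$ can be reached at cost $O(1)$ without touching its cluster, certify that it is derived and then list the pairs. This costs $O(\lambda)$.

**(B)** If an unread value of $\alpha$ will be available for the equation of the two positions, choose $u$, certify that it is derived, choose $t$ and $t'$, and assert the equation. The cost is
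$$O\Bigl(\sum_u\frac{\lambda}{\deg u}\cdot\frac{\deg u\,\deg u'}{N}\Bigr)=O(\lambda^2).$$

**(C)** If $\mathrm{Cl}(u)$ contains $u'$, or contains a vertex other than $u$ that has been read, choose $u$, join it to that vertex, and list the pairs. The cost is $O(\sum_u\deg u/N)=O(\lambda)$.

In the trial system, use (A) if $u$ has been read and (B) otherwise.

In the true system, let $z,z'$ be the roots. Use (C) if $z=z'$ or $z$ has been read. Use (B) if one root is unread and lies outside $U$ of the other tail. In the remaining case $z\in U(u')$, hence $z'\notin U(u)$, and $z'$ has been read. Reach $u'$ from $z'$ by links within $\mathrm{Cl}(u')$. This determines $u$ and leaves $\mathrm{Cl}(u)$ untouched, by Corollary 4.3(2). Now use (A). ∎

## 6 Geometry of the trial and true systems

### 6.1 Components and cycles

A path in a system between distinct blocks $B,B'$ is a *feedback path* if $\mathrm{Cl}(B)\subseteq U(B')$.

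**Proposition 6.1.** *With probability $1-O(\lambda)$, the event $\mathcal T$ holds and both systems have the following properties:*

1. *there is no feedback path;*
2. *every component has bounded size;*
3. *every cycle consists of base arcs.*

*Proof.* We treat $\Gamma=\Gamma_{\rm trial}$ first, and use its conclusions when treating $\Gamma=\Gamma_{\rm true}$.

Suppose that a link $\{i,j\}$ is not independent, and that no other link in its block has been asserted. Then the trial system has a cycle through the tail arcs of $i$ and $j$ whose other arcs belong to edges in asserted links. Call it a *detour*. A detour lies in $\Gamma$. This is immediate for the trial system. For the true system it holds because trial cycles are by then known to consist of base arcs.

*Step 1: short obstructions.* An *obstruction* is a feedback path or, in the true system only, a cycle with a marked arc. We show that, for any fixed bound on the length, an obstruction occurs with probability $O(\lambda)$.

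Given a short obstruction $P_0$, choose an obstruction $P$ with $U(P)\subseteq U(P_0)$. Minimize first $|U(P)|$ and then the number of cells. The length of $P$ is bounded, by (R1). Corollary 4.3(2) and Lemma 4.4 exclude the case of one cell.

Choose a block $B$ of $P$, other than an endpoint if $P$ is a path. By minimality, $\mathrm{Cl}(B)$ is disjoint from $U(B')$ for every other block $B'$ of $P$.

The rest of $P$ can be found at cost $O(q)$ without reading $\mathrm{Cl}(B)$. For a cycle, the rest is a path. For a feedback path, it consists of two paths, and the endpoint of one is reached through the set $U$ of the endpoint of the other.

We now apply Lemma 5.3 to $B$. If both its arcs are tail arcs, their link is independent. Otherwise we could replace the passage through $B$ by the rest of a detour. All asserted links lie in sets $U(\cdot)$ disjoint from $\mathrm{Cl}(B)$, so this would give an obstruction with smaller $U$. In the case of a cycle, the detour consists of base arcs, so the new closed walk still traverses a marked arc exactly once and contains a cycle through it.

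The total cost is $O(q/N)$.

*Step 2: bounded components.* Suppose that a shortest path $P_0$ between two blocks has exactly $2L$ cells. Among the paths $P$ between them with $U(P)\subseteq U(P_0)$, minimize $|U(P)|$. This path has bounded length and at least $2L$ cells. By Step 1 we may assume that it has no feedback subpath.

Remove $L$ nonconsecutive interior blocks. The remaining $L+1$ pieces cost $O(q)$ each. By Lemma 5.3, the removed blocks cost $O(1/N)$ each, since a detour would again contradict minimality. The total is $O(q\lambda^L)=O(\lambda)$. So the diameters are bounded.

Blocks have bounded degree by Corollary 4.3. Suppose a cell contains more than a sufficiently large constant number of ends. Their vertices are distinct, and clusters and the sets $U(v)$ are bounded. We can therefore select $L+1$ of these ends so that the leading vertex of each lies outside the sets $U$ of the vertices of the earlier ones. The first costs $O(q)$ and each later one costs $O(\lambda)$. This event also has probability $O(\lambda)$.

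Thus the components are bounded, and Step 1 now excludes obstructions of every length.

*Step 3: cycles in the trial system.* Consider a trial cycle with a marked arc and $k$ cells. We have $k\ge2$, because edges in one trial cell are not linked. Its labels add up to zero, since the sampler supplies a solution of the trial system.

Each cell of the cycle carries a pair of tail ends. Distinguish a pair containing a marked arc. Find the other $k-1$ pairs at cost $O(q)$ each, without asserting links. The label sum of the distinguished pair is now prescribed, so it costs $O(1)$ by Lemma 5.5.

Finally, assert $k-1$ of the $k$ links of the cycle. They form a forest on the trial cells. They are also independent of the links used to certify the derived tail, since a dependence would put a block from the cluster of that tail in the component of the cycle and give a feedback path. The total cost is $O(\lambda^{k-1})$. ∎

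Let $\mathcal S$ be the event of Proposition 6.1.

### 6.2 Vanishing sums of offsets

**Proposition 6.2.** *For either system $\Gamma$ and each $\ell\le L$,*
$$\mathbb E\bigl[\mathbf 1_{\mathcal S}\,\mathcal N_\ell(\Gamma)\bigr]=O(\lambda N^\ell).$$

*Proof.* When a path passes through a block by arcs of two different edges, call these edges a *path link*. Represent each of the $\ell+1$ pairs of blocks by a path with the fewest path links. The first path contains a marked arc, and the labels on all the paths add up to zero.

Suppose first that two of the paths, $P$ and $P'$, are related in one of these ways:

- $\mathrm{Cl}(B)\subseteq U(P')$ for a block $B$ of $P$;
- an edge of $P$ has the same trial cell as an edge of $U(P')$.

Then $P$ can be found from $P'$ at cost $O(1)$. The total is $O(q^\ell)=O(\lambda N^\ell)$, since $\ell\ge1$ here.

From now on we assume that no two paths are so related. As there are no feedback paths,
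$$\mathrm{Cl}(B)\cap U(B')=\emptyset\quad\text{for distinct blocks }B,B'\text{ on the paths.} \tag{6.1}$$

*Case 1: a path $P$ passes through a block $B$ by two head arcs,* belonging to edges $t,t'$.

Remove $B$ and find the resulting $\ell+2$ paths at cost $O(q^{\ell+2})$. Both $p_t+p_{t'}$ and $r(v_t)+r(v_{t'})$ are now prescribed. By (R1) and (R3), Lemma 5.4 finds $t,t'$ at cost $O(1)$.

Their link is independent. Otherwise a detour would join $B$ by base arcs to a block $B'\ne B$, containing an edge of an asserted link with the same trial cell as $t$. Since the paths are unrelated, $\mathrm{Cl}(B')\subseteq U(P)$. Since there is no feedback path, $B'$ must lie on $P$. But $P$ leaves $B$ by head arcs in both directions, so there would be a cycle with a marked arc.

Assert the link, open $v_t$, and assert $p_t'$. By (6.1), the required root is unread. The total cost is $O(q^{\ell+2}N^{-2})$, which suffices.

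*Case 2: no path passes through a block by two head arcs.*

Call a cell on a path *plain* if both its arcs on that path are tail arcs. Group the edges carrying the paths into *units*: two edges meeting at a plain cell form a unit, and every other edge is a unit by itself. Consecutive units are connected by a path link or by a cell that is not plain.

If there are $w$ units, there are $w-\ell-1$ connections. Moreover $w\ge2$, because the two labels at a single plain cell are different. We first find the units and then assert the connections.

*Finding the units.* Any unit costs $O(q)$, including the evaluation of the tails that it needs. We choose one distinguished unit last, when its label sum is prescribed. We claim that all the units together cost $O(q^{w-1})$.

If there is a head arc, distinguish a unit containing it. For a single edge $t$, the prescribed sum is $r(v_t)$ or $r(u_t)+r(v_t)$, so (R1) applies. For a pair it is
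$$r(u_t)+r(u_{t'})+r(v_t)\qquad\text{or}\qquad r(u_t)+r(u_{t'})+r(v_t)+r(v_{t'}).$$
Apply Lemma 5.4 with $\delta=0$. There are $O(q)$ candidate pairs by (R1). Condition (i) follows from (R1) or (R3), respectively. Condition (ii) holds because distinct ends at one vertex have distinct masks.

If there is no head arc, all units are pairs and some tail is derived. Distinguish a unit containing a derived tail of least out-degree. If $\Gamma$ is the trial system, or no other unit has a derived tail, the other units can be found without asserting links. Lemma 5.5 then gives cost $O(1)$.

Otherwise, let $u_1$ be a derived tail of another unit. Find that unit first, certifying that $u_1$ is derived, and later use Lemma 5.5 with $\Delta=\deg u_1$. Including this factor $\Delta$, the cost of the first unit is
$$O\Bigl(\sum_{u_1}\frac{\lambda}{\deg u_1}\,(\deg u_1)^2\Bigr)=O(q).$$
This proves the claim.

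*Asserting the path links.* So far we have asserted links only in sets $U(u)$, where $u$ is the tail of an edge on a path. We show that the path links are successively independent. Otherwise a path link of some path $P$ has a detour, which consists of base arcs.

If the detour uses only path links of $P$, reroute $P$ along it and shorten the resulting walk to a path. The given link disappears, because at most one of the two arcs of $P$ in its block is a head arc. No new path link is introduced. This contradicts the choice of $P$.

Otherwise, follow the detour to its first block $B'$ that is not traversed by a path link of $P$. Since the paths are unrelated, $\mathrm{Cl}(B')\subseteq U(u)$ for a tail $u$ on $P$. But $B'$ lies in the component of $P$, so this gives a feedback path.

Each path link therefore costs $1/N$.

*Asserting the remaining cells.* Open the vertices of all head arcs. By (6.1) and Corollary 4.3(1), their roots are distinct and unread. Each root occurs, with coefficient one, in the position of just one arc on the paths. Each cell that is not plain contains a head arc, so its equation costs $1/N$.

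The total cost in Case 2 is
$$O\bigl(q^{w-1}N^{-(w-\ell-1)}\bigr)=O(\lambda^{w-1}N^\ell)=O(\lambda N^\ell).\qquad∎$$

### 6.3 End of the proof of Theorem 1.1

On $\mathcal S$, the hypotheses of Lemma 3.1 hold for $\Gamma_0\subseteq\Gamma_{\rm trial}$ and for $\Gamma_0\subseteq\Gamma_{\rm true}$, with a bounded $\xi$. The base system has a solution because the trial system has one. Hence
$$\frac{Z(\Gamma_{\rm true})}{Z(\Gamma_{\rm trial})}\ \ge\ 1-\eta(\Gamma_{\rm true})-\eta(\Gamma_{\rm trial}).$$
This inequality is trivial if either $\eta$ is at least one.

For $\ell\le L$ we use Proposition 6.2. For $\ell>L$, the bound $\mathcal N_\ell\le(\xi q)^{\ell+1}$ gives a total contribution of $O(q\lambda^L)=O(\lambda)$. Thus $\mathbb E[\mathbf 1_{\mathcal S}\,\eta]=O(\lambda)$ for both systems. Propositions 4.1 and 6.1 now yield
$$P(\tau)\ge(1-O(\lambda))\,N^{-2q}$$
for every regular transcript.

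A transcript attainable by the adversary has probability $P(\tau)$ under $\Psi_5$. Under a uniform permutation its probability is
$$\frac1{N^2(N^2-1)\cdots(N^2-q+1)}\le\frac{N^{-2q}}{1-\lambda^2}.$$
So every regular transcript is at least $1-O(\lambda)$ times as likely under $\Psi_5$ as under a uniform permutation. By Lemma 2.1, the irregular transcripts have probability $O(\lambda)$ under the latter. The two laws of the transcript are therefore at total variation distance $O(\lambda)$. ∎

## 7 The optimal number of rounds

**Corollary 7.1.** *For $r\ge4$, let $\theta_r$ be the supremum of the $\theta$ for which $\mathrm{Adv}_r(\lfloor N^\theta\rfloor)\to0$ as $n\to\infty$. Then $\theta_4=1/2$ and $\theta_r=1$ for every $r\ge5$.*

*Proof.* For four rounds, the advantage is $O(q^2/N)$ by [7], and $O(N^{1/2})$ queries give constant advantage by [1, 10]. For $r\ge5$, Theorem 1.1 gives $\theta_r\ge1$.

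Conversely, $\Psi_r$ has at most $N^{rN}$ choices of round functions. A uniform permutation has at least $(N^2/2)^{rN}$ equally likely lists of answers on $rN$ fixed plaintexts. Testing whether the answers fit some choice of round functions therefore has advantage tending to one. ∎

For five rounds, the upper limit is also attained by Patarin's attack with $O(N)$ chosen plaintexts and $O(N)$ operations [2, 12].
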